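\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Normal cycles and the smoothness of taut sets.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\eps{\varepsilon}
\def\RR{\mathbb{R}}
\def\Nor{\operatorname{Nor}}
\def\Tan{\operatorname{Tan}}
\def\reach{\operatorname{reach}}
\def\dist{\operatorname{dist}}
\def\spec{\operatorname{spec}}
\def\im{\operatorname{im}}
\def\id{\operatorname{id}}
\renewcommand{\qedsymbol}{Q.E.D.}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle \setcounter{section}{-1}
\begin{abstract}
Tautness is a homological condition on the way a compact subset of
$\RR^n$ is cut by round spheres. Kuiper proved in 1984 that taut
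absolute neighborhood retracts in $\RR^3$ are smooth manifolds. We
settle the corresponding problem in all dimensions: every taut set
with finite total Betti number is a real analytic submanifold. The
proof represents the normal cycle of the set, in many ways, as the
graph of the differential of a function.
\end{abstract}
\tableofcontents

\section{Introduction.}
Let $H_*$ denote \v{C}ech homology with coefficients in a fixed field,
usually $\mathbb Z_2$. A nonempty compact connected set $X\subset\RR^n$
is called {\itshape taut} if the map
$$H_*(X\cap\Omega)\to H_*(X)$$
is injective whenever $\Omega$ is a closed ball, a closed half-space,
or the complement of an open ball. The notion originates in the work
of Banchoff \cite{banchoff} and Carter and West \cite{carter-west}.
Round spheres, ring cyclides of Dupin and compact isoparametric
submanifolds are taut. The subject is surveyed in \cite{cecil-ryan}.

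Much is known about taut sets which are assumed to be smooth
submanifolds. Pinkall \cite{pinkall} showed that they have the Dupin
property, and Ozawa \cite{ozawa} that their squared distance functions
are Morse--Bott. Kuiper's question whether they are algebraic was
answered positively by Cecil, Chi and Jensen \cite{ccj} in dimensions
at most four, and by Chi \cite{chi} in general.

The definition itself involves no differentiability. Kuiper
\cite{kuiper} studied it for arbitrary compact sets. He proved that a
taut absolute neighborhood retract (ANR) in $\RR^3$ is a point, a
circle, a round sphere, or a ring cyclide. This leaves the question,
which goes back to him, whether taut ANRs are smooth manifolds in every
dimension. We know of no earlier answer for general $n$, even for
topological manifolds. Our purpose is to give one.

\begin{main}
Let $X\subset\RR^n$ be a taut set with $\dim H_*(X)<\infty$, for
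instance a taut ANR. Then $X$ is a real analytic submanifold without
boundary, and its Zariski closure has the same dimension as $X$.

If moreover $X$ is scaled so that $\reach(X)>1$, then on the
$\frac18$-neighborhood of $X$ the derivatives of order $k$ of
$\dist(\cdot,X)^2$ are bounded in terms of $n$ and $k$ only.
\end{main}

The finiteness assumption cannot be dropped. If one removes from a
round 2-sphere infinitely many disjoint open round discs with dense
union, the remaining set is taut \cite{kuiper}.

We use a tool from the construction of the product of
valuations on manifolds by Alesker and Fu \cite{alesker-fu}. They
parametrize the normal cycle of a set by the nearest point map, and
identify it, for a convex set, with the differential cycle of a
function. The normal cycle then carries a construction made in one
chart over to another, while estimates of the reach keep the domain of
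the construction of definite size. We represent the normal cycle in a similar way, although we
do not need the product itself.

In outline the argument is this. A taut set with finite homology has
positive reach, and so it has a normal cycle in $\RR^n\times\RR^n$.
After a linear change of variables mixing the two factors, a piece of
this cycle becomes the graph of the differential of a $C^{1,1}$
function. We call such functions charts. We find a Morse theoretic form
of tautness which every chart inherits, and show that an entire
function with this property and with bounded Hessian is quadratic. It
follows that all charts have a definite size, no matter how close to
each other the principal curvatures are. This is the main step. It
produces round spheres of definite size along which the squared
distance to $X$ is a polynomial, and it controls the directions of
these spheres well enough to give smoothness.

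Section \ref{background} collects notation and known facts. In Section
\ref{cycles} we construct the normal cycle and its charts, and transfer
tautness to the charts. Section \ref{auxiliary} contains auxiliary
results on taut functions. The Main Theorem is proved in Section
\ref{proof}.

\section{Background.}\label{background}
Nothing in this section is new.

\subsection{Notation.}

$\bullet$ $B(x,r)$ is the open ball with center $x$ and radius $r$, and
$B_r=B(0,r)$.

$\bullet$ A {\itshape paraboloid} of {\itshape opening} $\kappa\in\RR$
is a function $q(u)=\frac\kappa2|u|^2+\langle a,u\rangle+c$.

$\bullet$ A $C^1$ function $\varphi$ is {\itshape twice differentiable}
at $x$ if $\nabla\varphi$ is differentiable at $x$. The derivative
$\nabla^2\varphi(x)$ is then symmetric.

$\bullet$ A critical point $x$ of $\varphi$ is {\itshape nondegenerate}
if $\nabla^2\varphi(x)$ exists and is invertible. Its {\itshape index}
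is the number of negative eigenvalues. These notions are invariant
under $C^1$ changes of coordinates. A $C^1$ function is {\itshape
Morse} if all its critical points are nondegenerate.

$\bullet$ $H^*$ and $H^*_c$ denote \v{C}ech cohomology and cohomology
with compact supports. By duality, tautness means that the maps
$H^*(X)\to H^*(X\cap\Omega)$ are onto.

\subsection{Sets of positive reach.}
The reach of a compact set $X$ is the supremum of all $r$ such that
each $y$ with $\dist(y,X)<r$ has a unique nearest point $\pi(y)\in X$.

\begin{theorem}[\cite{federer}, Theorem 4.8]\label{federer}
Let $\reach(X)>1$.

(1) For $z\in X$ the tangent cone $\Tan(X,z)$ is convex, and
$\dist(z+v,X)=o(|v|)$ for $v$ in it. Its polar cone is denoted by
$\Nor(X,z)$. For $|\xi|\le1$ one has $\xi\in\Nor(X,z)$ if and only if
$\pi(z+\xi)=z$.

(2) $\langle\xi,z'-z\rangle\le\frac12|\xi||z'-z|^2$ for $z,z'\in X$ and
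$\xi\in\Nor(X,z)$.

(3) On $\{\dist(\cdot,X)<\frac12\}$ the map $\pi$ is 2-Lipschitz, and
the gradient of $\frac12\dist(\cdot,X)^2$ is $\id-\pi$.
\end{theorem}

\subsection{Some Morse theory.}
By cutting off the Taylor remainder one can make a $C^1$ function
quadratic near a nondegenerate critical point. This change is
$C^1$-small and creates no critical points. Hence the critical groups
of such a point are those of its Hessian, and the usual Morse theory
applies; see \cite{chang}, Chapter I, and \cite{corvellec}. We use the
following facts.

\begin{lemma}\label{morse}
(1) If $\varphi$ is locally $C^{1,1}$ on an open subset, or on a
$C^{1,1}$ submanifold, of $\RR^n$, then $\varphi-\langle a,\cdot\rangle$
is Morse for almost every $a\in\RR^n$.

(2) Let $x$ be a nondegenerate critical point of $\varphi$ of index
$k$. If Morse functions $\varphi_j$ converge to $\varphi$ in $C^1$ near
$x$, then for large $j$ they have critical points of index $k$
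converging to $x$.

(3) Consider a $C^1$-continuous family of functions with connected
parameter space, and a continuous family of critical points of these
functions which are isolated, locally uniformly in the parameter. Then
the nondegenerate ones among these points all have the same index.

(4) Let $N$ be a closed $C^1$ manifold. Let $\Phi\in C^1(N\times\RR^m)$
be equal to $\ell(z)+\mu|v|^2$, $\mu\ne0$, outside a compact set. Put
$\Phi^c=\{\Phi\le c\}$ and let $T$ be large. If $c$ is a regular value
and the critical points in $\Phi^c$ are nondegenerate, then the number
of those of index $k$ is at least $\dim H_k(\Phi^c,\Phi^{-T})$.

A Morse function $\Phi$ of this kind has exactly $\dim H_*(N)$ critical
points if and only if the maps
$H_*(\Phi^c,\Phi^{-T})\to H_*(N\times\RR^m,\Phi^{-T})$ are injective
for all regular values $c$. It is then called perfect, and the above
inequalities are equalities.
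\end{lemma}

Part (1) is the Sard theorem for Lipschitz maps between spaces of equal
dimension, a consequence of the area formula.

\section{Taut sets and normal cycles.}\label{cycles}
From now on $X\subset\RR^n$ is a taut set with $\dim H_*(X)<\infty$.

\subsection{Taut sets have positive reach.}
The fixed point argument in the next lemma is borrowed from Vlasov's
work on Chebyshev sets \cite{vlasov}.

\begin{lemma}
$\reach(X)>0$.
\end{lemma}
\begin{proof}
A reduced \v{C}ech cohomology class vanishes on a neighborhood of any
given point. As $X$ is compact and $H^*(X)$ is finite dimensional,
there is $\eps>0$ such that all reduced classes vanish on all closed
subsets of diameter less than $4\eps$. By tautness the set $\Pi(q)$ of
points of $X$ nearest to $q$ is acyclic if $\dist(q,X)<2\eps$.

Let $0<r=\dist(p,X)<\eps$. The upper semicontinuous map
$$q\mapsto p+\tfrac13(p-\Pi(q))$$
sends points of $\overline{B(p,r)}$ to compact acyclic subsets of this
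ball. By the Eilenberg--Montgomery theorem \cite{em} it has a fixed
point. Thus $p=\frac34q+\frac14z$ for some $q$ and some $z\in\Pi(q)$.
Hence $z$ is the only point of $X$ nearest to $p$.
\end{proof}

We rescale $X$ once and for all so that $\reach(X)>1$.

\begin{lemma}
Every tangent cone of $X$ is a linear subspace.
\end{lemma}
\begin{proof}
Suppose that $v\in\Tan(X,x)$ and $-v\notin\Tan(X,x)$. The map
$z\mapsto\pi(z+\eps v)$ of $X$ to itself is homotopic to the identity,
and it omits $x$ for small $\eps>0$. Indeed, if $\pi(z_j+\eps_jv)=x$
and $\eps_j\to0$, then $(z_j-x)/\eps_j$ subconverges to some
$t\in\Tan(X,x)$. The vector $t+v$ is both tangent and normal at $x$, so
$t=-v$, which was excluded.

Thus the image of this map misses an open neighborhood $O\subset X$ of
$x$. If $B$ is an open ball with $X\cap B\subset O$, then
$H^*(X)\to H^*(X\setminus B)$ is injective. It is also onto, and
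therefore $H^*_c(X\cap B)=0$.

The groups $H_c^*(O)$ and $H_c^*(O\setminus\{x\})$ cannot both vanish.
So there is a largest $k\le n$ such that $H^k_c(W)\ne0$ for some open
$W\subset O$. By the Mayer--Vietoris sequence and the maximality of
$k$, the group $H^k_c(W)$ is generated by the images of the groups
$H^k_c(X\cap B)$ with $X\cap B\subset W$. This is a contradiction.
\end{proof}

The following consequence is known, cf.\ Lytchak \cite{lytchak}. We
include a proof.

\begin{corollary}
$X$ is a closed $C^{1,1}$ submanifold.
\end{corollary}
\begin{proof}
Put $T_z=\Tan(X,z)$. By Theorem \ref{federer}(2),
\begin{equation}\label{quadratic}
\dist(z'-z,T_z)\le\tfrac12|z'-z|^2\quad\mbox{for } z,z'\in X.
\end{equation}
Limits of normal vectors are normal. Hence the set $X'$ where
$\dim T_z$ takes its maximal value $m$ is open in $X$, and $T_z$ is
continuous on $X'$.

Let $x\in X'$, and let $P$ be the orthogonal projection onto $T_x$. By
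(\ref{quadratic}) the map $z\mapsto P(z-x)$ is biLipschitz near $x$.
Its image contains a neighborhood of $0$, because
$P(\pi(x+v)-x)=v+o(|v|)$ for $v\in T_x$. So near $x$ the set $X$ is a
graph over $T_x$. By (\ref{quadratic}) this graph is $C^{1,1}$, with a
curvature bound independent of $x$.

Extend the graph inside $X'$ over larger and larger balls of $T_x$. Up
to a radius independent of $x$ its slope stays below 1. At a boundary
point of such a graph the tangent cone contains an $m$-dimensional
half-space, so the point lies in $X'$ and the graph extends further.
Thus each point of $X'$ is the center of an $m$-disc in $X$ of fixed
size and bounded curvature. It follows that $X'$ is closed, and
$X'=X$.
\end{proof}

\subsection{Charts of the normal cycle.}
Put
$$f=\tfrac12\dist(\cdot,X)^2,\qquad U=\{\dist(\cdot,X)<\tfrac12\}.$$
As in \cite{alesker-fu}, the map $y\mapsto(\pi(y),y-\pi(y))$, $y\in U$,
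parametrizes a part of the conic normal cycle
$\{(z,\xi):\xi\in\Nor(X,z)\}$. The linear map $(z,\xi)\mapsto(z+\xi,\xi)$
takes this part to the graph of $\nabla f$.

The map $\nabla f$ is 3-Lipschitz on $U$. Let $D\subset U$ be the set,
of full measure, where $f$ is twice differentiable, and write
$A(x)=\nabla^2f(x)$. The normal space at $\pi(x)$ is nonzero, and
$A(x)$ is the identity on it. For $\kappa\in\RR$ put
$$F_\kappa(y)=\nabla f(y)-\kappa y.$$
Let $q_{x,\kappa}$ be the paraboloid of opening $\kappa$ which has the
same value and gradient at $x$ as $f$.

\begin{definition}\label{regular}
A pair $(x,\kappa)$ is {\itshape admissible} if $x\in D$,
$\dist(x,X)<\frac14$, $|\kappa|\le9$, and
$$w=w(x,\kappa):=\dist(\kappa,\spec A(x))>0.$$
Let $0<\delta\le\frac1{10}$. An admissible pair is {\itshape
$\delta$-regular} if for each $u\in B_{\delta^2}$ the equation
\begin{equation}\label{chart-eq}
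F_\kappa(y)=F_\kappa(x)+wu
\end{equation}
has exactly one solution $y=y(u)$ in $B(x,\delta)$, and the map
$u\mapsto y(u)$ is $\frac1{2\delta}$-Lipschitz. The {\itshape chart} at
$(x,\kappa)$ is then the function
$$g(u)=\langle u,y(u)-x\rangle-\frac1w(f-q_{x,\kappa})(y(u)),
\qquad u\in B_{\delta^2}.$$
\end{definition}

A $\delta$-regular pair is $\delta'$-regular for all $\delta'<\delta$.
The map $u\mapsto y(u)$ is biLipschitz onto an open subset of
$B(x,\delta/2)$. Differentiation gives
\begin{equation}\label{chart-der}
g(0)=0,\qquad\nabla g(u)=y(u)-x,\qquad
\nabla^2g(u)=w\,(A(y(u))-\kappa)^{-1},
\end{equation}
where $g$ is twice differentiable at $u$ exactly when $y(u)\in D$. Thus
the graph of $\nabla g$ is again an affine image of a piece of the
normal cycle.

\subsection{Tautness in a chart.}

\begin{definition}
Let $V\subset\RR^n$ be open, $\varphi\in C^1(V)$, and
$0<\Theta\le\infty$. A {\itshape test} for $\varphi$ consists of a
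compact set $K\subset V$, a number $c$, and a function
$\tilde\varphi\in C^1(V)$ such that
\begin{itemize}
\item $\tilde\varphi\le\varphi$, and $\varphi-\tilde\varphi$ is
supported in the interior of $K$;
\item $|\nabla\varphi|<\Theta$ and $|\nabla\tilde\varphi|<\Theta$ on $K$;
\item the critical points of $\varphi$ and of $\tilde\varphi$ in $K$
with value at most $c$ are nondegenerate.
\end{itemize}
Let $n_k(\varphi,c)$ and $n_k(\tilde\varphi,c)$ be the numbers of these
critical points of index $k$. We call $\varphi$ {\itshape
$\Theta$-minimal} if $n_k(\tilde\varphi,c)\ge n_k(\varphi,c)$ for all
tests and all $k$.

A locally $C^{1,1}$ function $g$ is {\itshape $\Theta$-taut} if
$\pm g-q$ is $\Theta$-minimal for both signs and all paraboloids $q$.
\end{definition}

The critical points counted in a test are finite in number. Since they
are isolated, neither function has a critical value on $K$ in $(c,c']$
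if $c'>c$ is close to $c$. Note also that if $g$ is $\Theta$-taut, then
$r^{-2}g(r\,\cdot)$ is $(\Theta/r)$-taut.

\begin{lemma}\label{closed}
Let $\varphi_j$ be $\Theta_j$-minimal Morse functions which converge to
$\varphi$ locally in $C^1$, and let $\Theta_j\to\Theta$. Then $\varphi$
is $\Theta$-minimal.
\end{lemma}
\begin{proof}
Take a test for $\varphi$, and $c'$ as above. After shrinking $K$ we
may assume that no counted point lies on $\partial K$. Let $\beta$ be a
cutoff function supported in the interior of $K$, equal to 1 near the
support of $\varphi-\tilde\varphi$ and near all counted points. Put
\begin{equation}\label{patch}
\tilde\varphi_j=\beta(\tilde\varphi-\eps_j)+(1-\beta)\varphi_j,
\qquad\eps_j=\max_K|\varphi_j-\varphi|.
\end{equation}
Then $\tilde\varphi_j\le\varphi_j$, and $\tilde\varphi_j\to\tilde\varphi$
in $C^1$ on $K$. For large $j$ the critical points of $\tilde\varphi_j$
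in $K$ with value at most $c'$ are those of $\tilde\varphi$. By
minimality and Lemma \ref{morse}(2),
$$n_k(\tilde\varphi,c)=n_k(\tilde\varphi_j,c')\ge n_k(\varphi_j,c')
\ge n_k(\varphi,c).$$
\end{proof}

Now we show that tautness passes to every chart. The device used is a
generating function quadratic at infinity, familiar from symplectic
topology (see e.g.\ \cite{viterbo}).

\begin{theorem}\label{transfer}
The chart at a $\delta$-regular pair is $(\delta/2)$-taut.
\end{theorem}
\begin{proof}
We have $\kappa\ne1$ since $1\in\spec A(x)$. Put $a=F_\kappa(x)$, and
for $(z,u)\in X\times\RR^n$ define
$$y(z,u)=\frac{z+a+wu}{1-\kappa},\qquad
G(z,u)=\frac{|z+a+wu|^2}{2w(1-\kappa)}-\frac{|z|^2}{2w}
-\langle u,x\rangle+\mbox{const}.$$
Then $\nabla_uG=y(z,u)-x$, and $w\nabla_zG$ is the component of
$y(z,u)-z$ tangent to $X$. For $u\in B_{\delta^2}$ let
$z(u)=\pi(y(u))$. By (\ref{chart-eq}) we have $y(z(u),u)=y(u)$. Hence
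$z(u)$ is a critical point of $G(\cdot,u)$, and $G(z(u),u)=g(u)$ for a
suitable choice of the constant.

\medskip
{\itshape Step 1. If $z$ is a critical point of $G(\cdot,u)$ and
$|y(z,u)-y(u)|<\delta/2$, then $z=z(u)$.}

Put $y=y(z,u)\in B(x,\delta)$. The vector $\xi=y-z=\kappa y+a+wu$ is
normal at $z$. It differs from $\nabla f(y(u))$ by $\kappa(y-y(u))$,
so $|\xi|\le\frac14+5\delta<1$. Therefore $z=\pi(y)$ and
$\xi=\nabla f(y)$. Thus $y$ solves (\ref{chart-eq}), and $y=y(u)$.

\medskip
{\itshape Step 2. If $y(u)\in D$, then $dG$ is differentiable at
$(z(u),u)$, and $z(u)$ is a nondegenerate critical point of
$G(\cdot,u)$. Its index does not depend on $u$.}

Write $z=z(u)$, $y=y(u)$, $A=A(y)$. Let $(z',u')$ be at a small
distance $s$ from $(z,u)$, and put $y'=y(z',u')$ and
$\tau=w\nabla_zG(z',u')$. Then $\tau=O(s)$ and $z'=\pi(y'-\tau)$. Hence
$$z'-z=(1-A)(y'-y-\tau)+o(s).$$
It follows that $1-A$ is invertible on $T_zX$, and that $\tau$ is
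differentiable at $(z,u)$. The derivative of $\tau$ in $z$ is the
operator $(1-\kappa)^{-1}-(1-A)^{-1}$ on $T_zX$. It is invertible
because $\kappa\notin\spec A$. The index is constant by Step 1 and
Lemma \ref{morse}(3).

\medskip
{\itshape Step 3.} Let $\varphi=\pm g-q$, and put
$\Phi(z,u)=\pm G(z,u)-q(u)$. For all openings of $q$ but one,
completing the square gives
$$\Phi(z,u)=\ell(z)+\mu|u-\alpha(z)|^2,$$
where $\mu\ne0$, $\alpha$ is affine, and $\ell$ is a paraboloid. The
linear part of $\ell$ is an invertible affine function of the linear
part of $q$. By Lemmas \ref{morse}(1) and \ref{closed} we may therefore
assume that $\Phi$ has this form, and that $\varphi$ and $\ell|_X$ are
Morse. Since $X$ is taut, $\ell|_X$ has exactly $\dim H_*(X)$ critical
points. Hence $\Phi$ is perfect.

Take a test $(K,c,\tilde\varphi)$ with $\Theta=\delta/2$. Choose
$c<c_1<c_2$ so that $\Phi$, $\varphi|_K$ and $\tilde\varphi|_K$ have no
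critical values in $(c,c_2]$. Near each counted critical point of
$\tilde\varphi$ at which $g$ is not twice differentiable, make
$\tilde\varphi$ quadratic and tilt it slightly, so as to move the
critical point to a point where $g$ is twice differentiable. All this
takes place in the interior of $K$. We get a function $\hat\varphi$
with
$$n_k(\hat\varphi,c_2)=n_k(\tilde\varphi,c),\qquad
\hat\varphi\le\varphi+c_2-c_1,\qquad
|\nabla\hat\varphi|<\delta/2\mbox{ on }K.$$
Put $\hat\Phi(z,u)=\Phi(z,u)+(\hat\varphi-\varphi)(u)$.

The functions $\Phi$ and $\hat\Phi$ have the same critical points with
$u\notin K$. At a critical point of $\hat\Phi$ with $u\in K$ we have
$|y(z,u)-y(u)|=|\nabla\hat\varphi(u)|<\delta/2$. By Step 1 these are
exactly the points $(z(u),u)$ with $u$ critical for $\hat\varphi$, and
the critical values agree. By Step 2 those with value at most $c_2$ are
nondegenerate, of index $\iota+\operatorname{index}(u)$, where $\iota$
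is the constant index of $\pm G(\cdot,u)$. The same holds for $\Phi$
and $\varphi$.

Finally, $\Phi^{c_1}\subset\hat\Phi^{c_2}$, and
$\Phi^{-T}=\hat\Phi^{-T}$ for large $T$. So the injective map
$H_*(\Phi^{c_1},\Phi^{-T})\to H_*(X\times\RR^n,\Phi^{-T})$ factors
through $H_*(\hat\Phi^{c_2},\hat\Phi^{-T})$. By Lemma \ref{morse}(4),
$\hat\Phi$ has at least as many critical points of each index below
$c_2$ as $\Phi$. Discarding those with $u\notin K$, we get
$n_k(\tilde\varphi,c)\ge n_k(\varphi,c)$.
\end{proof}

\section{Auxiliary results.}\label{auxiliary}
\setcounter{subsection}{1}\setcounter{theorem}{0}
This section deals with taut functions only. What we need later are
Lemma \ref{minimum} and Proposition \ref{flat}.

\begin{lemma}\label{minimum}
Let $\varphi$ be $\Theta$-taut near $\overline{B_{5r}}$, with
$100|\nabla\varphi|<\Theta$ on $\overline{B_{5r}}$. Let $x\in B_r$ be a
critical point of $\varphi$. Assume one of the following:

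(a) $\nabla^2\varphi(x)$ exists and is positive semidefinite;

(b) $\varphi>\varphi(x)$ on $\overline{B_{5r}}\setminus B_r$.

\noindent Then $\varphi\ge\varphi(x)$ on $B_r$.
\end{lemma}
\begin{proof}
Put $K=\overline{B_{5r}}$, and choose a finite $N\le\Theta/100$ with
$|\nabla\varphi|<N$ on $K$. Fix a smooth convex function $\theta$ with
$\theta(t)=\max(t,0)$ for $|t|\ge1$ and $\theta''>0$ on $(-1,1)$. For a
function $\chi$ and small $\eta>0$ we shall use the smoothed minimum
$$\tilde\varphi=\varphi-\eta\,\theta\big((\varphi-\chi)/\eta\big)\le\varphi.$$
Its gradient is $(1-\theta')\nabla\varphi+\theta'\nabla\chi$. Suppose
that $\varphi(y)<\varphi(x)$ for some $y\in B_r$.

\medskip
(a) By adding a small paraboloid and using Lemma \ref{morse}(1),(2), we
may assume that $\varphi$ is Morse and $x$ has index 0. Take
$\varphi(y)<m<\varphi(x)$, a small $\eps>0$, and
$$\chi(u)=m+\eps|u-y|^2+\frac{7N}r\,(|u-y|-2r)_+^2.$$
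Then $\chi(x)<\varphi(x)$, $\chi>\varphi$ on $K\setminus B_{4r}$, and
$|\nabla\chi|<60N$ on $K$. The only critical point of $\chi$ is $y$,
where $\chi>\varphi$. We choose $m$ so that $\varphi\ne\chi$ at all
critical points of $\varphi$ in $K$.

At a critical point of $\tilde\varphi$ in the zone
$|\varphi-\chi|\le\eta$, the gradients of $\varphi$ and $\chi$ have
opposite directions. Their lengths are bounded above and below
independently of $\eta$. Hence $\theta''$ and
$|\nabla\varphi-\nabla\chi|$ are bounded below there. For small $\eta$,
therefore, $\nabla^2\tilde\varphi$ has a negative eigenvalue wherever
it exists near such a point.

Make $\tilde\varphi$ Morse by adding a small generic negative affine
function, cut off near these critical points. The critical points of
index 0 of the resulting function are among those of $\varphi$, and $x$
is not one of them. This contradicts minimality.

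\medskip
(b) Arbitrarily near to $x$ there are points which are nondegenerate
critical points of $\varphi$ plus a small paraboloid. So we may again
assume that $\varphi$ is Morse. Choose $c>\varphi(x)$ with $\varphi>c$
on $K\setminus B_r$, and put
$$\chi(u)=\min_K\varphi+\frac Nr(|u|^2-r^2).$$
Then $\chi<\varphi$ on $\overline{B_r}$, $\chi>\varphi$ on
$K\setminus B_{4r}$, and $|\nabla\chi|\le10N$. For small $\eta$ we have
$\tilde\varphi=\chi$ near $K\cap\{\tilde\varphi\le c\}$. So
$\tilde\varphi$ has a single critical point in $K$ with value at most
$c$. But $\varphi$ has at least two, namely $x$ and its minimum point.
This contradicts minimality.
\end{proof}

\begin{proposition}\label{liouville}
An $\infty$-taut function $g$ on $\RR^n$ with Lipschitz gradient is a
polynomial of degree at most two.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. After
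subtracting a paraboloid we may assume that the supremum of the least
eigenvalue of $\nabla^2g$, over all points where it exists, is 0. By
Lemma \ref{minimum}(a), applied on large balls,
$g(u)\ge-\eps|u|^2-C_\eps$ for every $\eps>0$. Hence for all $y$ and
all $\eps>0$ the function
\begin{equation}\label{tilt}
g(u)-\langle\nabla g(y),u\rangle+\eps|u-y|^2
\end{equation}
tends to $+\infty$. By Lemma \ref{minimum}(b) it is minimal at $y$.
Letting $\eps\to0$, we see that $g$ is convex.

Suppose that the image of $\nabla g$ lies in no affine hyperplane.
After subtracting a linear function we then have $g\to+\infty$. For $y$
near a minimum point of $g$, Lemma \ref{minimum}(b) applies to
(\ref{tilt}) on a fixed large ball also for small $\eps<0$. Thus
$\nabla^2g(y)$ is positive definite for almost all such $y$. This
contradicts our normalization.

So after a rotation and the subtraction of a linear function we have
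$g(u_1,u')=g'(u')$. It remains to check that $g'$ is $\infty$-taut. Let
$\varphi'=\pm g'-q'$. By Lemma \ref{closed} we may assume that the
opening $\kappa$ of $q'$ is not zero. Put
$\varphi=\varphi'-\frac\kappa2u_1^2$. Given a test for $\varphi'$ with
function $\tilde\varphi'$, consider
$$\tilde\varphi=\varphi+\beta(u_1/R)(\tilde\varphi'-\varphi'),$$
where $\beta$ is a cutoff function equal to 1 on $[-1,1]$. For large
$R$ all critical points of $\varphi$ and $\tilde\varphi$ lie on
$\{u_1=0\}$. They are those of $\varphi'$ and $\tilde\varphi'$, with
the same values and a common shift of index. Hence the minimality of
$\varphi$ implies that of $\varphi'$.
\end{proof}

\begin{proposition}\label{flat}
Let $g_j$ be $\Theta_j$-taut on $B_{R_j}$, where
$\Theta_j,R_j\to\infty$. Assume that $g_j(0)=0$, $\nabla g_j(0)=0$, and
that the maps $\nabla g_j$ have a common Lipschitz constant. After
passing to a subsequence there is a symmetric matrix $S$ with the
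following properties.

(1) $\nabla g_j(u)\to Su$ locally uniformly.

(2) The eigenvalues of $\nabla^2g_j$ converge to those of $S$, locally
uniformly on the sets where $\nabla^2g_j$ exists.

(3) Let $\kappa_j\to\kappa\notin\spec S$. There are $R$ and $C$ such
that, for large $j$ and all $a\in B_1$, the equation
$\nabla g_j(u)-\kappa_ju=a$ has exactly one solution in $B_R$. This
solution is $C$-Lipschitz in $a$.
\end{proposition}
\begin{proof}
A subsequence converges locally in $C^1$. The limit is $\infty$-taut by
Lemmas \ref{morse}(1) and \ref{closed}. So (1) follows from Proposition
\ref{liouville}.

Let $\kappa_j\to\kappa\notin\spec S$ and $a_j\to a$, and assume that
the functions
$\varphi_j=g_j-\frac{\kappa_j}2|u|^2-\langle a_j,u\rangle$ are Morse.
Their limit $\varphi$ has one critical point; let $B_R$ contain it.
Test $\varphi_j$ with the function (\ref{patch}), taking
$\tilde\varphi=\varphi$ and $K=\overline{B_R}$. Together with Lemma
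\ref{morse}(2) this shows that for large $j$ the function $\varphi_j$
has exactly one critical point in $B_R$, and that its index is the
index of $S-\kappa$.

Let $u_j$ be a bounded sequence such that $\nabla^2g_j(u_j)$ exists.
Let $\kappa$ lie outside the spectra of $S$ and of all these matrices.
Then $u_j$ is a nondegenerate critical point of
$g_j-\frac\kappa2|u|^2-\langle a_j,u\rangle$ for a bounded sequence
$a_j$. By Lemma \ref{morse}(1),(2) and the preceding paragraph,
$\nabla^2g_j(u_j)-\kappa$ and $S-\kappa$ have the same index for large
$j$. This proves (2).

For (3), choose $R$ so that $|(S-\kappa)u|>2$ when $|u|=R$. For large
$j$ put $F=\nabla g_j-\kappa_j\id$ and $O=B_R\cap F^{-1}(B_1)$. The
Lipschitz map $F\colon O\to B_1$ is proper, and almost every $a$ has
exactly one preimage $h(a)$. By (2), $\det DF$ has constant sign and
$\|DF^{-1}\|$ is bounded independently of $j$. For a smooth vector
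field $\psi$ with compact support in $B_1$, the area formula and the
Piola identity give
$$\int_{B_1}h\operatorname{div}\psi
=\int_Ou\,(\operatorname{div}\psi)(F)\,|\det DF|
=-\int_ODF^{-1}\psi(F)\,|\det DF|.$$
The last integral is at most $C\int|\psi|$ in norm. Hence $h$ has a
Lipschitz representative, with a constant independent of $j$. The
identities $F\circ h=\id$ and $h\circ F=\id$ hold almost everywhere,
the second because $\det DF\ne0$. By continuity they hold everywhere.
\end{proof}

Fix $\delta$. If $g_j$ are charts at $\delta$-regular pairs and
$r_j\to0$, then by Theorem \ref{transfer} the proposition applies to
$r_j^{-2}g_j(r_j\,\cdot)$. We call $S$ a {\itshape blow-up} of $(g_j)$
at the scales $r_j$.

\section{Proof of the Main Theorem.}\label{proof}
In the compactness arguments below the set $X$ may vary along the
sequence. Hence the constants do not depend on $X$.

\subsection{The size of the charts.}

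\begin{theorem}\label{size}
There is $\delta=\delta(n)>0$ such that every admissible pair is
$\delta$-regular.
\end{theorem}

We pass from one chart to another as follows. Let $(x,\kappa)$ be
$\delta$-regular with chart $g$. Let $(x,\kappa')$ be admissible, with
$\kappa'=\kappa+tw$ and $|t|\le M$. Put $w'=w(x,\kappa')$, so that
$w'\le(M+1)w$. For $y=y(u)$ the equation
$F_{\kappa'}(y)=F_{\kappa'}(x)+w'v$ reads
\begin{equation}\label{change}
u-t\nabla g(u)=\frac{w'}w\,v.
\end{equation}

\begin{lemma}\label{criterion}
Let $\rho<\delta^2$ and $C\ge1$. Assume that for $|v|<\rho/C$ equation
(\ref{change}) has exactly one solution $u\in B_\rho$, and that it is
$C$-Lipschitz in $v$. Then $(x,\kappa')$ is $c\rho$-regular, where
$c=c(\delta,M,C)>0$.
\end{lemma}
\begin{proof}
Existence and the Lipschitz bound are clear for small $c$. Let
$|v|<(c\rho)^2$, and let $y\in B(x,c\rho)$ satisfy
$F_{\kappa'}(y)=F_{\kappa'}(x)+w'v$. Then $y$ solves (\ref{chart-eq})
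with $u=\frac{w'}wv+t(y-x)$, and $|u|\le(2M+1)c\rho<\rho$. Hence
$y=y(u)$ and $u$ solves (\ref{change}). This proves uniqueness.
\end{proof}

The next lemma lets $\kappa$ jump over a group of eigenvalues.

\begin{lemma}\label{jump}
If $|t|\le M$ and $w'\ge w/M$, then $(x,\kappa')$ is $\delta'$-regular
with $\delta'=\delta'(n,\delta,M)$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such data with $(x_j,\kappa_j')$ not
$\frac1j$-regular. We may assume that $t_j\to t$, and that the charts
$g_j$ have a blow-up $S$ at the scales $r_j=j^{-1/2}$. By
(\ref{chart-der}) the eigenvalues of $1-t_j\nabla^2g_j(0)$ are the
numbers $(\lambda-\kappa_j')/(\lambda-\kappa_j)$ with
$\lambda\in\spec A(x_j)$. Their absolute values are at least
$1/(1+M^2)$. By Proposition \ref{flat}(2), $1-tS$ is invertible.

Hence for large $j$ the assumption of Lemma \ref{criterion} holds, with
$\rho$ a fixed multiple of $r_j$ and with a fixed $C$. For $t\ne0$ this
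is Proposition \ref{flat}(3), and for $t=0$ it is the contraction
principle. Since $jr_j\to\infty$, we get a contradiction.
\end{proof}

The following lemma lets $\kappa$ come arbitrarily close to an
eigenvalue.

\begin{lemma}\label{approach}
Let $\lambda=\kappa\pm w$ be an eigenvalue of $A(x)$. For all $\kappa'$
strictly between $\kappa$ and $\lambda$ the pair $(x,\kappa')$ is
$\delta'$-regular with $\delta'=\delta'(n,\delta)$.
\end{lemma}
\begin{proof}
Let $\lambda=\kappa+w$; in the other case replace $g$ by $-g$. By Lemma
\ref{jump} we may assume that $t=1/(1+\eps)$ with $0<\eps\le1$. Then
$w'=(1-t)w$. In terms of $h=\frac12|u|^2-g$, equation (\ref{change})
becomes
\begin{equation}\label{prox}
\nabla h(u)=\eps(v-u).
\end{equation}
We have $h(0)=0$, $\nabla h(0)=0$ and $\nabla^2h(0)\ge0$. Fix
$r=r(\delta)$ so small that the gradient condition of Lemma
\ref{minimum} holds in the applications below. Part (a) of that lemma
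gives $h\ge0$ on $\overline{B_{5r}}$. Fix $\rho=\rho(\delta)\le r/10$
such that $h\le r^2/20$ on $B_\rho$.

We claim that if $u,v\in B_\rho$ satisfy (\ref{prox}), then
\begin{equation}\label{strong}
h(s)+\frac\eps2|s-v|^2-\frac\eps4|s-u|^2\ge h(u)+\frac\eps2|u-v|^2
\quad\mbox{for all }s\in B_r.
\end{equation}
Assume first that $h(u)\le\eps r^2/20$. The left hand side has a
critical point at $s=u$, with value at most $0.07\eps r^2$. For
$r\le|s|\le5r$ it is at least $0.1\eps r^2$. So (\ref{strong}) follows
from Lemma \ref{minimum}(b).

Assume now that $h(u)=\eps_1r^2/20$ with $\eps<\eps_1\le1$. Then
(\ref{prox}) holds with $\eps_1$ and
$v_1=u+\frac\eps{\eps_1}(v-u)\in B_\rho$ in place of $\eps$ and $v$.
The first case, with $s=0$, gives
$h(u)\le\eps_1\rho^2/2\le\eps_1r^2/200$. So this case does not occur,
and the claim is proved.

For $|v|<\rho/2$, a minimum point $u$ of $h+\frac\eps2|\cdot-v|^2$ on
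$\overline{B_r}$ satisfies $|u-v|\le|v|$. So it lies in $B_\rho$ and
solves (\ref{prox}). If $(u_1,v_1)$ and $(u_2,v_2)$ are two solutions
in $B_\rho$, adding the two inequalities (\ref{strong}) gives
$$|u_1-u_2|^2\le2\langle u_1-u_2,v_1-v_2\rangle.$$
Thus Lemma \ref{criterion} applies with $C=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{size}]
The spectrum of $A(x)$ lies in $[-3,3]$. By the contraction principle
the pairs $(x,\pm9)$ are $\frac1{10}$-regular. Lemma \ref{approach}
then takes care of all admissible $\kappa$ in the two unbounded
components of $\RR\setminus\spec A(x)$.

We treat the bounded components in order of decreasing length. Let $J$
be one of them, of length $l$. Let $J'$ be the nearest component to the
right of $J$ which is longer than $J$, and let $e$ be its left
endpoint. The point $e+l/2\in J'$ has already been treated. Both this
point and the midpoint of $J$ have $w=l/2$, and they are at distance at
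most $nl$ from each other. Lemma \ref{jump} with $M=2n$ takes care of
the midpoint, and Lemma \ref{approach} of the rest of $J$. There are
fewer than $n$ bounded components, so the final $\delta$ depends only
on $n$.
\end{proof}

From now on $\delta$ is the constant of Theorem \ref{size}.

\subsection{Spheres of definite size.}
By Proposition \ref{flat}(2), applied to blow-ups of the chart at
$(x,9)$, the eigenvalues of $A$ are continuous on
$D\cap\{\dist(\cdot,X)<\frac14\}$. Call a point of this set {\itshape
generic} if the number of distinct eigenvalues is constant near it in
$D$. The multiplicities are then locally constant too. The number of
distinct eigenvalues is lower semicontinuous and bounded, so generic
points are dense in $\{\dist(\cdot,X)<\frac14\}$.

The following statement replaces the Dupin property of \cite{pinkall}.

\begin{proposition}\label{spheres}
There is $\rho=\rho(n)>0$ with the following property. Let $x$ be
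generic, and let $\lambda$ be an eigenvalue of $A(x)$ with eigenspace
$E$. Then there is a set $\Sigma\ni x$, either an affine subspace or a
round sphere of radius at least $\rho$, such that $T_x\Sigma=E$ and
$f-q_{x,\lambda}$ vanishes together with its gradient on
$\Sigma\cap B(x,\rho)$.
\end{proposition}
\begin{proof}
We may assume that $x=0$. Put $q=q_{x,\lambda}$ and $d=\dim E$. For a
small $r_0=r_0(n)<\delta^2$ let
$$Y=\{y\in B_{r_0}:\nabla f(y)=\nabla q(y)\}.$$

{\itshape Step 1.} Fix $w\in(0,1)$ less than half the distance from
$\lambda$ to the other eigenvalues. For $x'\in D$ near $x$ let
$\lambda'$ be the eigenvalue of $A(x')$ near $\lambda$. Put
$q'=q_{x',\lambda'}$ and $e=f-q'$. We claim that
\begin{equation}\label{contact}
|e(y)|\le|\nabla e(y)|^2/w\quad\mbox{for all }y\in Y.
\end{equation}

Let $g$ be the chart at $(x,\kappa)$, where $\kappa=\lambda\mp w$, and
put $\tau=\lambda'-\kappa$. In this chart $y=y(u)$ with $u=\pm y$, and
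$x'=y(u')$ with $u'$ small. We have $w(u-u')=\nabla e(y)+\tau(y-x')$.
Substituting this into the definition of $g$, we find
$$g(u')+\langle\nabla g(u'),u-u'\rangle+\frac w{2\tau}|u-u'|^2-g(u)
=\frac1w\Big(e(y)+\frac{|\nabla e(y)|^2}{2\tau}\Big).$$
The number $w/\tau$ is the largest eigenvalue of $\nabla^2g(u')$ if
$\kappa=\lambda-w$, and the smallest if $\kappa=\lambda+w$. By Lemma
\ref{minimum}(a), which applies when $r_0$ is small in terms of
$\delta$, the left hand side is nonnegative in the first case and
nonpositive in the second. Since $|\tau|\ge w/2$, this proves
(\ref{contact}). Taking $x'=x$ we see that $f=q$ on $Y$.

\medskip
{\itshape Step 2.} Let $0<\eta<\frac12$. By Proposition
\ref{flat}(1),(2) there is $r=r(n,\eta)<r_0/2$ such that every chart
$g$ satisfies $|\nabla g(u)-Su|\le\eta r$ on $\overline{B_r}$, for some
symmetric $S$ with the same eigenvalues as $\nabla^2g(0)$.

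Apply this to the charts at $(x,\lambda-s)$, and let $s\downarrow0$.
Along a subsequence the matrices $S$ converge to an orthogonal
projection $P$ of rank $d$, and the maps $\nabla g$ converge uniformly.
By (\ref{chart-eq}) the limit takes values in $Y$. With $E'=\im P$ we
get a continuous map
\begin{equation}\label{disc}
\gamma\colon E'\cap\overline{B_r}\to Y,\qquad|\gamma(u)-u|\le\eta r.
\end{equation}
In particular $Y\ne\{0\}$.

\medskip
{\itshape Step 3.} Fix $v\in\RR^n$, and take points $x'=tv+o(t)$ in $D$
with $t\downarrow0$. Then, coefficientwise,
$$(q'-q)(y)=t\langle(A(x)-\lambda)v,y\rangle
+\frac{\lambda'-\lambda}2|y|^2+o(t).$$
On $Y$ we have $e=q-q'$ and $\nabla e=\nabla(q-q')$. So by
(\ref{contact}) the last expression is $o(t+|\lambda'-\lambda|)$ on
$Y$. As $Y\ne\{0\}$, it follows that $\lambda'-\lambda=O(t)$. Hence
$\langle v,(A(x)-\lambda)y\rangle/|y|^2$ is the same for all
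$y\in Y\setminus\{0\}$. Since $v$ is arbitrary, there is $b\in E^\perp$
such that
$$Y\subset\Sigma:=\{y:y^\perp=|y|^2b\},$$
where $y^\perp$ is the component of $y$ in $E^\perp$. The set $\Sigma$
is either $E$ or a round $d$-sphere tangent to $E$ at $0$.

By (\ref{disc}), $\Sigma$ passes within $\eta r$ of every point of the
$d$-disc $E'\cap B_r$. If $\eta=\eta(n)$ is small, this forces $\Sigma$
to have radius at least $r$, and $P$ to be injective on
$\Sigma\cap B_{2r}$. By Brouwer's theorem the image of $P\circ\gamma$
contains $E'\cap B_{r/2}$. Hence $Y\supset\Sigma\cap B_{r/2}$.
\end{proof}

\subsection{Smoothness.}
We deduce smoothness of $f$ from its smoothness along these spheres, in
the spirit of Journ\'e's lemma \cite{journe}. That lemma does not apply
here, since the eigenspaces of $A$ need not form continuous foliations.
We use a blow-up argument instead.

Fix $k\ge2$. For a polynomial $P$ let $\|P\|$ be the largest absolute
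value of its Taylor coefficients at the point $o$ under consideration.

\begin{lemma}\label{improve}
There are $\theta,\eta\in(0,\frac18)$, depending only on $n$ and $k$,
with the following property. Let $\dist(o,X)<\frac18$ and $r\le\eta$.
Let $P$ be a polynomial of degree at most $k$ such that
$$\sup_{B(o,r)}|f-P|\le\eps,\qquad r^{k+1}(1+\|P\|)\le\eta\eps.$$
Then $\sup_{B(o,\theta r)}|f-P'|\le\theta^{k+1/2}\eps$ for some
polynomial $P'$ of degree at most $k$.
\end{lemma}
\begin{proof}
Consider a sequence of such data with $\eta_j\to0$, and put
$$Q_j(v)=\eps_j^{-1}(f-P_j)(o_j+r_jv),\qquad v\in B_1.$$
It suffices to show that a subsequence converges uniformly on $B_{1/2}$
to a polynomial $Q$ of degree at most $kn$. Indeed $|Q|\le1$ there, so
on $B_\theta$ the polynomial $Q$ differs from its Taylor polynomial of
degree $k$ by at most $C(n,k)\theta^{k+1}$. If
$C(n,k)\theta^{1/2}<\frac12$, the lemma follows by contradiction.

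\medskip
{\itshape Step 1.} Take a sphere of Proposition \ref{spheres} through a
generic point of $B(o_j,r_j/2)$, and write it locally as a graph over
its tangent space. On it $f-P_j$ is a paraboloid minus $P_j$. In the
graph coordinates its derivatives of order $k+1$ are at most
$C(1+\|P_j\|)$. Therefore:

\smallskip
($*$) along the rescaled sphere the derivatives of order $k+1$ of $Q_j$
are at most $C\eta_j$.

\smallskip
\noindent Since $|Q_j|\le1$, the first derivatives of $Q_j$ along the
sphere at the generic point are bounded. The eigenspaces are orthogonal
and span $\RR^n$, and generic points are dense. Hence $\nabla Q_j$ is
bounded on $B_{1/2}$, uniformly in $j$. A subsequence converges
uniformly to a function $Q$. Below, statements about $Q$ on an affine
subspace refer to the part of that subspace in $B_{1/2}$.

\medskip
{\itshape Step 2.} We prove the following claim by induction on $d$.

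{\itshape Along any subsequence, let $(x_j,\kappa_j)$ be admissible
pairs with $(x_j-o_j)/r_j\to v$, whose charts $g_j$ have a blow-up $S$
at the scales $r_j$. Let $\sigma\ne0$ be an eigenvalue of $S$, with
eigenspace $E$ of dimension $d$. Then for every $u$ the function $Q$ is
a polynomial of degree at most $kd$ on $v+Su+E$.}

We may assume that $v'=v+Su$ lies in $B_{1/2}$. Choose generic points
$x_j'=x_j+\nabla g_j(u_j)$ with $u_j/r_j\to u$. Then
$(x_j'-o_j)/r_j\to v'$. Put $w_j=w(x_j,\kappa_j)$. By (\ref{chart-der})
and Proposition \ref{flat}(2), exactly $d$ eigenvalues of $A(x'_j)$,
counted with multiplicity, have the form
$\kappa_j+w_j/\sigma+o(w_j)$. The others are at distance at least
$cw_j$ from these, with $c>0$. After passing to a subsequence we are in
one of two cases.

{\itshape Case 1: the $d$ eigenvalues coincide.} Call their common
value $\kappa_j'$. The corresponding spheres through $x_j'$, rescaled,
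subconverge to an affine subspace $v'+E'$ of dimension $d$. By ($*$),
$Q$ is a polynomial of degree at most $k$ on it.

{\itshape Case 2: they do not all coincide.} Let $\kappa_j'$ be the
midpoint of the largest gap between them. Then $w(x_j',\kappa_j')$ is
comparable to their diameter, and it is $o(w_j)$. Let $S'$ be a blow-up
at the scales $r_j$ of the charts $g_j'$ at $(x_j',\kappa_j')$. By
(\ref{chart-der}) and Proposition \ref{flat}(2), $S'$ has rank $d$, and
both $1$ and $-1$ are eigenvalues of $S'$. So $E'=\im S'$ is a direct
sum of eigenspaces $E_i'$ of dimensions $d_i<d$. By induction, $Q$ is a
polynomial of degree at most $kd_i$ on every translate of $E_i'$ in
$v'+E'$. By interpolation in each group of variables, $Q$ is a
polynomial of degree at most $kd$ on $v'+E'$.

It remains to see that $E'=E$ in both cases. Let $e\in E'$. There are
points $y_j=x_j'+r_je+o(r_j)$ such that
$$F_{\kappa_j'}(y_j)-F_{\kappa_j'}(x_j')=o(w_jr_j).$$
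In Case 1 take them on the spheres. In Case 2 take
$y_j=x_j'+\nabla g_j'(r_ju')$, where $S'u'=e$. Since
$(\kappa_j'-\kappa_j)/w_j\to1/\sigma$, we get
$$F_{\kappa_j}(y_j)=F_{\kappa_j}(x_j)+w_jr_j\big(u+e/\sigma+o(1)\big).$$
By the uniqueness in Definition \ref{regular},
$y_j=x_j+\nabla g_j\big(r_j(u+e/\sigma+o(1))\big)$. In the limit
$Su+e=S(u+e/\sigma)$, that is, $e\in E$. The dimensions of $E'$ and $E$
agree, so the claim is proved.

\medskip
{\itshape Step 3.} Apply the claim with $\kappa_j=9$. Then $S$ is
invertible by (\ref{chart-der}) and Proposition \ref{flat}(2). So $Q$
is a polynomial of degree at most $k\dim E$ on every translate of every
eigenspace $E$ of $S$. Hence $Q$ is a polynomial of degree at most
$kn$.
\end{proof}

\begin{theorem}\label{smooth}
The function $f$ is $C^\infty$ on $\{\dist(\cdot,X)<\frac18\}$, and its
derivatives of order $k$ are bounded there in terms of $n$ and $k$. The
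set $X$ is a $C^\infty$ submanifold.
\end{theorem}
\begin{proof}
Fix $o$, and put $r_l=\theta^lr_0$, $\eps_l=\theta^{l(k+1/2)}$ and
$P_0=0$. We apply Lemma \ref{improve} repeatedly to get polynomials
$P_l$ with $|f-P_l|\le\eps_l$ on $B(o,r_l)$. As long as they exist,
$\|P_{l+1}-P_l\|\le C\eps_lr_l^{-k}$. Hence $\|P_l\|\le C'r_0^{-k}$
with $C'=C'(n,k)$, and
$$r_l^{k+1}(1+\|P_l\|)\le(1+C')\,r_0\,\eps_l.$$
So the process never stops if $r_0=\eta/(1+C')$. The limit $P_o$ of the
polynomials $P_l$ satisfies
$$|f(y)-P_o(y)|\le C''|y-o|^{k+1/2}\mbox{ on }B(o,r_0),
\qquad\|P_o\|\le C'',$$
with $C''=C''(n,k)$. By Campanato's characterization of H\"older spaces
\cite{campanato}, such a uniform estimate implies that $f$ is locally
$C^{k,1/2}$, with Taylor polynomials $P_o$. As $k$ is arbitrary, the
first statement follows.

Thus $\pi=\id-\nabla f$ is smooth. Its restriction to $z+T_zX$ is a
smooth parametrization of $X$ near $z$.
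\end{proof}

\subsection{Analyticity.}
For smooth $X$ the remaining statements are contained in Chi's theorem
\cite{chi}. Proposition \ref{spheres} gives a short independent proof,
through the counting argument of Bos, Levenberg, Milman and Taylor
\cite{blmt}.

\begin{proposition}\label{analytic}
The Zariski closure of $X$ has dimension $m=\dim X$, and $X$ is real
analytic.
\end{proposition}
\begin{proof}
Let $x$ be a generic point close to $X$. The eigenvalues $\lambda\ne1$
of $A(x)$ are close to 0, and their eigenspaces span $T_{\pi(x)}X$. On
the corresponding sphere of Proposition \ref{spheres} the map $\pi$ is
a homothety with ratio $1-\lambda$. Hence each point of a dense subset
of $X$ is the midpoint of $m$ orthogonal segments or circular arcs in
$X$ of a fixed length.

A polynomial $P$ of degree $N$ restricts to such a curve as an
algebraic or trigonometric polynomial $T$ of degree at most $N$. The
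inequalities of Bernstein and Videnskii (see \cite{borwein}) state that
$|T'(0)|$ is at most $N/\omega$, respectively $N/\sin(\omega/2)$, times
the maximum of $|T|$ on $[-\omega,\omega]$. Therefore the gradient of
$P|_X$ is at most $CN\max_X|P|$.

Consequently $P|_X$ is determined by its values on a net of mesh
$1/(2CN)$ in $X$. So the restrictions to $X$ of polynomials of degree
at most $N$ form a space of dimension $O(N^m)$. This is the Hilbert
function of the Zariski closure of $X$, which thus has dimension $m$.
Finally, a $C^\infty$ submanifold contained in a real analytic set of
the same dimension is real analytic (\cite{malgrange}, Chapter VI,
Proposition 3.11).
\end{proof}

Theorem \ref{smooth} and Proposition \ref{analytic} together give the
Main Theorem.

\end{document}
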